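\documentclass[leqno,10pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem*{mainrem}{Remark}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
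\newcommand{\fA}{\mathfrak A}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fR}{\mathfrak R}
\newcommand{\Nm}{\mathbf N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{\Large\bfseries\boldmath Non-vanishing modulo $p$ of Hecke $L$-values for non-CM quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a quadratic extension of an imaginary quadratic field $K$. Let $\psi$ be a critical Hecke character of $L$ whose infinity type comes from $K$, and suppose that $\psi$ itself does not come from $K$. Fix a split prime $\fl$ of $K$. We prove that, for all but finitely many primes $p$ inert in $K$, a positive proportion of the twists of $\psi$ by characters of $K$ of $\fl$-power conductor have a normalized $L$-value which is a $p$-adic unit. The field $L$ need not be a CM field. The proof rests on a reciprocity law: modulo every power of $p$, the additive twists of $L(\psi,0)$ form a modular symbol for a Bianchi group.
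\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $p$ and $\ell$ be different primes. Washington proved that the $p$-adic valuations of Dirichlet $L$-values stay bounded under twists of $\ell$-power conductor \cite{Was,Sin}. One expects in general that normalized critical $L$-values in an $\ell$-adic family of twists are usually as indivisible by $p$ as they can be. For algebraic Hecke characters of CM fields this non-vanishing problem has a long history, which we recall below.

Critical Hecke characters exist over every number field containing a CM field, and Kings and Sprang have shown that their $L$-values are integral multiples of CM periods \cite{KS}. So the problem makes sense for all these fields. The known methods, however, evaluate an algebraic function or a modular form at a set of torsion points or CM points. If the field is not CM, the $L$-value is an integral over a cycle of positive dimension defined by the units, and there are no such points. To our knowledge the problem has been open for all totally imaginary non-CM fields, apart from characters whose $L$-function factors into Hecke $L$-functions of CM fields.

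We treat the non-CM fields of smallest degree, the quartic ones, at inert primes $p$. The abelian surface behind the $L$-values then has supersingular reduction. Modulo each power of $p$ it acquires symmetries which it does not have in characteristic zero, and these symmetries relate the different twists to one another.

\subsection*{Main results}

Let $K\subset\C$ be an imaginary quadratic field with ring of integers $\cO$ and class number $h$. Let $L/K$ be a quadratic extension with involution $\sigma$ and relative norm $N$. Absolute norms are written $\Nm$. Let $\psi$ be a Hecke character of $L$ of conductor $\ff$ with
\[
 \psi((\alpha))=\frac{\overline{N\alpha}^{\,j}}{(N\alpha)^k}\quad\text{for }\alpha\equiv1 \bmod \ff,
 \qquad k\geq1,\ j\geq0 .
\]
Every critical character of a totally imaginary quartic non-CM field has this form for a suitable $K\subset \C$. The character $\psi/\psi^\sigma$ has finite order. \emph{We always assume $\psi\neq\psi^\sigma$.} In the excluded case the $L$-function of $\psi$ is a product of two Hecke $L$-functions of $K$.

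Fix a prime $\fl$ of $K$, with residue characteristic $\ell$ and ramification index $e_\fl$. For a primitive ray class character $\xi$ of $K$ put
\[
 \cL(\xi)=\frac1\Omega\sum_{\fn\subset\cO}\frac{A(\fn)\xi(\fn)}{(\Nm\fn)^{s}}\Big|_{s=0},
 \qquad
 A(\fn)=\sum_{\substack{\fA\subset\cO_L,\ N\fA=\fn\\ (\fA,\ff\fl)=1}}\psi(\fA).
\]
Here $\Omega$ is the period of \cite{KS} for the infinity type of $\psi$, so that $\cL(\xi)$ is algebraic (see \S\ref{ss:proofs}). If the conductor of $\xi$ is a large power of $\fl$, then $\Omega\cL(\xi)$ is the primitive value $L(\psi\cdot\xi\circ N,0)$.

\begin{mainthm}[Non-vanishing modulo $p$]\label{thm:A}
For all but finitely many primes $p$ inert in $K$, the following holds at every place of $\overline\Q$ above $p$. For all $t$ in an infinite arithmetic progression, there are $\gg\ell^{t/e_\fl}$ characters $\xi$ of conductor $\fl^t$ for which $\cL(\xi)$ is a unit. In particular, if $\ell$ splits in $K$, the characters with $\cL(\xi)$ a unit have positive lower density among all characters of $\fl$-power conductor, ordered by conductor.
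\end{mainthm}

Central values, which occur for $k=j+1$, are included. If $K=\Q(i)$ and $\ell=5$, for example, the characters in question are exactly those of the $\Z_5$-extension of $K$ unramified outside $\fl$.

Theorem~\ref{thm:A} follows from a statement about an individual prime $p$. Fix an isomorphism $\C\cong\overline\Q_p$, and let $v$ be the resulting valuation on $\C$.

\begin{mainthm}[The minimal valuation is attained in the $\fl$-adic tower]\label{thm:B}
Let $p$ be inert or ramified in $K$. Suppose that $p\nmid h\,\ell\,(\Nm\fl-1)\,\Nm\ff$ and that the order of $\psi/\psi^\sigma$ is not a power of $p$. Then, as $\xi$ runs over all ray class characters of $K$ of conductor prime to $p$, the numbers $v(\cL(\xi))$ have a finite minimum $\mu$. For all $t$ in an infinite arithmetic progression, there are $\gg\ell^{t/e_\fl}$ characters $\xi$ of conductor $\fl^t$ with $v(\cL(\xi))=\mu$.
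\end{mainthm}

\begin{mainrem}[What remains open]\rm
The method says nothing when $p$ splits in $K$, or when $[L:K]>2$. It gives a positive proportion of twists for split $\fl$, whereas one expects all but finitely many twists for which the root number does not force vanishing. We have no formula for $\mu$ at the finitely many primes excluded in Theorem~\ref{thm:A}.
\end{mainrem}

For characters of $K$ itself, the $\fl$-adic tower was treated by Gillard \cite{Gil}, Lamplugh \cite{Lam} and recently Tanaka \cite{Tan}. Anticyclotomic towers over CM fields were studied at ordinary $p$ by Hida \cite{Hid}, Hsieh \cite{Hsi}, He \cite{He} and Burungale--He--Tian--Ye \cite{BHTY}. The last paper also describes the present status of the earlier ones. Non-ordinary $p$ are allowed, for self-dual characters of imaginary quadratic fields, by Finis \cite{Fin} and Burungale--He--Kobayashi--Ota \cite{BHKO}. For non-CM fields, the available results concern algebraicity, integrality and $p$-adic interpolation \cite{Har,BCG,KS}.

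Several ideas used below come from earlier work. Bannai and Kobayashi \cite{BK} generated the $L$-values of $K$ by a section of the Poincar\'e bundle. Kings and Sprang \cite{KS} replaced this section by a unit-equivariant coherent class characterized by its residue, and our class $\eta_M$ is a version of theirs on the uncompleted bundle. Proposition~\ref{prop:analytic} is the counterpart of \cite[Corollary~3.28]{KS}, which is written as a quadratic torus integral in \cite[\S3.6]{Du}. Isometric automorphisms of the product of an abelian variety with its dual are familiar from derived categories \cite{Orl}. Modular symbols were applied to non-vanishing modulo $p$ for cusp forms by Ash--Stevens \cite{AS}, Kim--Sun \cite{KiS} and Kwon \cite{Kwo}. Our choice of auxiliary primes in \S\ref{ss:symbols} follows the treatment of Mennicke symbols in \cite{BMS}, and the use of Frobenius conjugates of a twist goes back to \cite{Was,Sin}.

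\subsection*{Overview of the approach}

Let $E$ be an elliptic curve with complex multiplication by $\cO$, and put $\cB=\cO_L\otimes_\cO E$. The $L$-values are periods of a degree one cohomology class of the Poincar\'e bundle $\cP$ on an open subset of $\cB\times\cB^\vee$, taken with respect to a unit $\eps$ of $L$.

Modulo $p^m$, the norm form of $L/K$ and a quaternion endomorphism of $E$ give a skew quasi-isogeny $J\colon\cB\to\cB^\vee$. Through $J$, a congruence subgroup $\Gamma\subset\mathrm{SL}_2(\cO)$ acts on $\cB\times\cB^\vee$, preserves $\cP$ and commutes with $\eps$. For $r\in K$ we construct a class with poles along $0\times\cB^\vee$ and along translates of the graph of $Jr$. Its period is an additive twist $Z(r)$ of the $L$-value. A comparison of residues shows that $Z(\gamma r)-Z(r)$ modulo $p^m$ is independent of $r$ for $\gamma\in\Gamma$.

We then suppose that $Z$ vanishes modulo the relevant ideal at all fractions with $\fl$-power denominator. An explicit matrix shows that $Z$ is invariant under a dilation which is expanding at $\fl$. Since the Euler factors at $\fl$ have been removed, this forces $Z$ to be $\Gamma$-invariant. A Hecke relation then shows that $Z$ vanishes identically.

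\subsection*{Outline of the paper}

Section~1 constructs $J$, the additive character it determines, and the action of $\Gamma$. Section~2 defines the equivariant classes and computes their periods over $\C$. Section~3 proves the reciprocity law. Section~4 deduces the two theorems.

\section{Abelian schemes with supersingular reduction}

In this section we describe the additional symmetries of the Poincar\'e bundle modulo $p^m$. From now on $p$ does not split in $K$, and $\C$ is identified with $\overline\Q_p$. For an integer $n$, the subscript $(n)$ means that the integers prime to $n$ are inverted.

\subsection{The Serre tensor surface and a skew quasi-isogeny}

The elliptic curve $\C/\cO$ has a model $E$ with good reduction and $\cO$-action over a finite extension of $\Q_p$. Let $W\subset\C$ be the valuation ring of the maximal unramified extension of that field, and put $R_m=W/p^mW$. We work over a base $R$ equal to $W$, $R_m$ or $\C$. Put
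\[
 \cB=\cO_L\otimes_\cO E,\qquad \cA=\cB\times\cB^\vee,\qquad D=0\times\cB^\vee .
\]
Then $\cB(\C)=V/\cO_L$, where $V=L\otimes_K\C=\C^2$ and $N(z_1,z_2)=z_1z_2$. Torsion points of order prime to $p$ are defined over $W$. In particular every $\alpha\in\cO_{L,(p)}$ gives a section of $\cB$.

Let $\cP$ be the Poincar\'e bundle on $\cA$, rigidified along both axes, and write $\cP(z,y)$ for its pullback along a point $(z,y)$. It is biadditive, and
\[
 \cP(\lambda z,y)\cong\cP(z,\lambda^\vee y),\qquad \cP(z,fz')\cong\cP(z',f^\vee z)
\]
for $\lambda\in\mathrm{End}(\cB)$ and $f\in\mathrm{Hom}(\cB,\cB^\vee)$. Isomorphisms of rigidified line bundles on an abelian scheme are unique, so all such identifications are compatible with each other.

The sheaves $R^i\pr_{2*}\cP$ vanish for $i\ne2$, and $R^2\pr_{2*}\cP$ is an invertible sheaf on the zero section (\cite[\S13]{Mum}, and \cite[\S1.2]{Lau} over a base). Hence
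\begin{equation}\label{eq:mumford}
 H^i(\cA,\cP)=0\quad(i\neq2),\qquad H^2(\cA,\cP)\xrightarrow{\ \sim\ }H^2(\cB\times0,\cO_\cB).
\end{equation}
Fix a generator $\omega$ of $H^0(\cB,\Omega^2_{\cB/W})$. The fundamental class of the origin, divided by $\omega$, lies in the local cohomology group $H^2_0(\cB,\cO_\cB)$. Its pullback to $\cA$ is killed by the ideal of $D$. Multiplying it by the rigidification of $\cP|_D$, we obtain
\[
 \delta\in H^2_D(\cA,\cP).
\]
Under \eqref{eq:mumford} and the trace isomorphism $H^2(\cB,\cO_\cB)\cong R$ given by $\omega$, the class $\delta$ maps to $1$.

A unit $\eps\in\cO_L^\times$ with $N\eps=1$ acts on $\cA$ by $(\eps,(\eps^\vee)^{-1})$. It preserves $\cP$, $\omega$ and $\delta$.

\begin{lem}\label{lem:J}
There are compatible quasi-isogenies $J\colon\cB\to\cB^\vee$ over the rings $R_m$ such that
\[
 J^\vee=-J,\qquad \lambda^\vee J\lambda=J\circ N\lambda\quad(\lambda\in\cO_L).
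\]
In particular, $\rho^\vee J=J\rho$ and $(J\rho)^\vee=-J\rho$ for $\rho\in K$.
\end{lem}

\begin{proof}
Quasi-isogenies lift uniquely from the special fibre to $R_m$ \cite[Lemma~1.1.3]{Kat}, so we may work over $\overline{\mathbb F}_p$. There $E$ is supersingular. The quaternion algebra $\mathrm{End}^0(E)$ contains an element $u\neq0$ of trace zero with $u\rho=\bar\rho u$ for all $\rho\in K$.

A $K$-basis of $L$ and the product polarization identify both $\cB$ and $\cB^\vee$ with $E^2$ up to isogeny. Duality becomes the conjugate transpose of quaternion matrices. Let $S\in M_2(K)$ be the Gram matrix of the form $\mathrm{Tr}_{L/K}(\alpha\beta^\sigma)$. It is symmetric and invertible, and $\lambda^{\mathsf t}S\lambda=N\lambda\cdot S$. Thus $J=uS$ has the required properties.
\end{proof}

\subsection{The additive character}

Let $\fa_m$ be the fractional ideal of those $\rho\in K$ for which $J\rho$ is twice a homomorphism over $R_m$. Away from $p$ it does not depend on $m$. For $\rho\in\fa_m$ put $\cM_\rho=(1,J\rho)^*\cP$. This line bundle on $\cB$ is trivial, because $f=J\rho/2$ satisfies
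\[
 (1,f)^*\cP\cong(1,f^\vee)^*\cP\cong(1,f)^*\cP^{-1}.
\]
On $\ker(J\rho)$ the rigidification of $\cP$ gives a second trivialization of $\cM_\rho$. Dividing the first trivializing section by the second, we get a function
\[
 Q_\rho\colon\ker(J\rho)\longrightarrow\mathbb G_m .
\]
Biadditivity and Lemma~\ref{lem:J} give
\begin{equation}\label{eq:Q}
 Q_{\rho+\rho'}(z)=Q_\rho(z)Q_{\rho'}(z),\qquad Q_{\rho N\lambda}(z)=Q_\rho(\lambda z)\quad(\lambda\in\cO_L),
\end{equation}
whenever the right-hand sides are defined. Moreover $Q_\rho(z+z')/Q_\rho(z)Q_\rho(z')$ compares the rigidifications on the two sides of $\cP(z',J\rho z)\cong\cP(z,(J\rho)^\vee z')$. For $\rho\neq0$ it is therefore, up to inversion, the duality pairing between $\ker (J\rho)$ and $\ker((J\rho)^\vee)$. This pairing is perfect \cite[\S15]{Mum}.

\begin{lem}\label{lem:Psi}
There is a character $\Psi=\prod_{\fr\nmid p}\Psi_\fr\colon K\to W^\times$, where $\Psi_\fr$ is a character of $K_\fr/\fa_1\cO_\fr$, with the following properties.
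\begin{enumerate}
\item If $\rho\in\fa_m$ and the section $\alpha\in\cO_{L,(p)}$ lies in $\ker(J\rho)$, then $Q_\rho(\alpha)=\Psi(\rho N\alpha)$ in $R_m$.
\item If $0\ne\rho\in\fa_1$, and $a\in\cO$ is prime to $p$ with $(\Nm a)^2>\deg(J\rho)$, then $\Psi$ is non-trivial on $\rho a^{-1}\cO$. In particular, every $\Psi_\fr$ is non-trivial.
\end{enumerate}
\end{lem}

\begin{proof}
For $\rho\in\fa_m\cO_{(p)}$ choose an integer $n$ prime to $p$ with $n\rho\in\fa_m$, and put $\Psi(\rho)=Q_{n^2\rho}(1/n)$. By \eqref{eq:Q} this is independent of $n$, additive in $\rho$, and trivial on $\fa_m$. So it is a character of
\[
 \fa_m\cO_{(p)}/\fa_m=\bigoplus_{\fr\nmid p}K_\fr/\fa_1\cO_\fr .
\]
Its values are roots of unity of order prime to $p$. They lift uniquely to $W$, and the lifts do not depend on $m$. We regard $\Psi$ as a character of $K$ through the natural map to this direct sum.

For (1), write $\alpha=\lambda/n$ with $\lambda\in\cO_L$. Then \eqref{eq:Q} gives
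\[
 Q_\rho(\lambda/n)=Q_{\rho N\lambda}(1/n)=Q_{n^2\rho N\lambda}(1/n^2)=\Psi(\rho N\lambda/n^2).
\]
If (2) failed, then $Q_{\rho a}$ would be $1$ on $\cB[a]$ by (1). So $\cB[a]$ would be an isotropic subgroup of order $(\Nm a)^2$ in a group scheme of order $(\Nm a)^2\deg(J\rho)$ with a perfect pairing. This is impossible. For the last assertion, let $a$ generate a large power of $\fr$.
\end{proof}

\subsection{The action of a Bianchi group}

For $n\in\cO$ let $\Gamma(n)\subset\mathrm{SL}_2(\cO)$ be the principal congruence subgroup.

\begin{prop}\label{prop:action}
Let $X\subset\cA$ be an infinitesimal neighbourhood of a torsion section over $R_m$. If the integer $n$ is sufficiently divisible, then
\[
 \gamma(z,y)=(az+bJ^{-1}y,\ Jcz+d^\vee y),\qquad\gamma=\smat abcd\in\Gamma(n),
\]
defines an action of $\Gamma(n)$ on $(\cA,\cP)$ over $R_m$ which commutes with the units of norm one. The action is trivial on $X$, on $\cP|_X$ and on $H^2(\cA,\cP)$.
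\end{prop}

\begin{proof}
Take $n$ such that $nJ$ and $nJ^{-1}$ are twice homomorphisms. Conjugation by $1\times J$ turns $\gamma$ into the standard matrix action on $\cB\times\cB$, and $\eps$ into $(\eps,\eps)$. So we have a group action commuting with $\eps$. By biadditivity,
\[
 \gamma^*\cP\cong\cP(z,Jacz)\otimes\cP(adz,y)\otimes\cP(-bcz,y)\otimes\cP(bdJ^{-1}y,y).
\]
The first factor comes from $\cM_{ac}$ and is trivial. The last is trivial for the same reason. Hence $\gamma^*\cP\cong\cP$.

\emph{The action on $\cP|_X$.} All data descend to a finite subring of $R_m$. Over that ring, choose an integer $t\geq1$ which kills $X$ and the group $H^0(X,\cO_X)^\times$. After enlarging $n$ we may write $\gamma=1+tg$, with $g=2tg_0$ and $g_0\in\mathrm{End}(\cA)$. In particular $\gamma$ is the identity on $X$.

Put $\langle g\rangle=(1+g)^*\cP\otimes\cP^{-1}\otimes g^*\cP^{-1}$, which is additive in $g$ by the theorem of the cube. Since $\cP$ is symmetric,
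\[
 \gamma^*\cP\cong\cP\otimes\mathcal N^{\,t},\qquad \mathcal N=(g^*\cP)^t\otimes\langle g\rangle .
\]
Here $\mathcal N$ is the square of the symmetric bundle $\mathcal N_1=((tg_0)^*\cP)^{2t}\otimes\langle tg_0\rangle$. As $\mathcal N^{\,t}$ is trivial, $\mathcal N_1$ lies in $\mathrm{Pic}^0$. It is thus also antisymmetric, so $\mathcal N$ is trivial. The equation $g|_X=0$ gives a second trivialization of $\mathcal N|_X$, whose $t$-th power induces the identity of $\cP|_X$. So $\gamma$ acts on $\cP|_X$ by the $t$-th power of a unit, that is, trivially.

\emph{The action on $H^2$.} Let $n\geq3$ be divisible also by $p^m$ and by the conductor of $L/K$. By \eqref{eq:mumford}, $\gamma^*$ acts by a character $\kappa(\gamma)\in R_m^\times$. Its value is the trace of the pullback of $\delta$ along $z\mapsto(az,Jcz)$. Thus $\kappa$ is trivial on the matrices $\smat1b01$. By Dirichlet's theorem we may therefore assume that $c\neq0$ and that $a$ is a prime element with $(\Nm a)^2>\deg(Jc)$.

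The pullback of $\delta$ is supported on the \'etale group $\cB[a]$. Under $\cP(az,Jcz)\cong\cP(z,-Jacz)$, the trivialization coming from $az=0$ becomes the one used to define $Q_{-ac}$. Since $a^*\omega=a^2\omega$, Lemma~\ref{lem:Psi}(1) gives
\[
 \kappa(\gamma)=a^{-2}\sum_{z\in\cB[a]}Q_{-ac}(z)^{-1}=a^{-2}\sum_{\alpha\in\cO_L/a\cO_L}\Psi(cN\alpha/a).
\]
The prime $a\equiv1\bmod n$ splits in $L$, so $N$ is the form $xy$ on $(\cO/a)^2$. The character $\Psi(c\,\cdot/a)$ of $\cO/a$ is non-trivial by Lemma~\ref{lem:Psi}(2). Hence the sum is $\Nm a$, and $\kappa(\gamma)=\bar a/a=1$ in $R_m$.
\end{proof}

\section{Equivariant classes with values in the Poincar\'e bundle}

We define classes over $W$ by their residues, and then identify their periods with partial $L$-values. Fix an auxiliary prime number $q\neq p$.

\subsection{Algebraic construction}

Let $\eps$ be a unit of norm one and infinite order. Let $U\subset\cA$ be an $\eps$-stable open set, and let $\mathcal F$ be an equivariant line bundle with $H^0(U,\mathcal F)=0$. A torsor under $\mathcal F$ on $U$ has no non-trivial automorphisms. So if its class $\eta\in H^1(U,\mathcal F)$ is invariant, then $\eps$ lifts uniquely to the torsor. For an $\eps$-stable subscheme $X\subset U$ which is finite over $R$, choose a section $s$ of the torsor over $X$ and define the \emph{period}
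\[
 \per_X(\eta)=\eps^*s-s\ \in\ H^0(X,\mathcal F)_\eps
\]
in the module of coinvariants. In other words, $\per_X$ is the restriction map
\[
 H^1(U,\mathcal F)^\eps=H^1(U,\eps^\Z;\mathcal F)\longrightarrow H^1(X,\eps^\Z;\mathcal F)
\]
in equivariant cohomology. It is additive. It commutes with shrinking $U$, with base change, and with traces along equivariant finite \'etale maps. Each open set $U$ used below arises from one without sections by removing a closed subset of fibrewise codimension two, so it has no sections either.

For a positive integer $M$ prime to $p$ put
\[
 f_0=[M]\times1\colon\cA\to\cA,\qquad\cP_M=f_0^*\cP,\qquad Y_M=\cB^\vee\smallsetminus\cB^\vee[M].
\]
On every fibre of $\cB\times Y_M\to Y_M$, the bundle $\cP_M$ is a non-trivial element of $\mathrm{Pic}^0$. Therefore
\begin{equation}\label{eq:acyclic}
 H^\bullet(\cB\times Y,\cP_M)=0\qquad\text{for every open }Y\subset Y_M .
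\end{equation}
Let $\delta_M$ be the component of $f_0^*\delta$ along $D$. We call the boundary map of a localization sequence the \emph{residue}. By \eqref{eq:acyclic} there is a unique class
\[
 \eta_M\in H^1((\cB\smallsetminus0)\times Y_M,\cP_M)
\]
with residue $\delta_M$. It is $\eps$-invariant and compatible with base change.

\begin{defn}\rm
An \emph{elementary function} is a function $\Phi(\alpha)=\chi(\alpha-x_0)$ on a coset $x_0+\cO_L$, where $x_0\in\cO_{L,(p)}\smallsetminus\cO_L$ and $\chi$ is a character of $(\cO_L,+)$ whose order is finite, prime to $p$ and divisible by $q$.
\end{defn}

Fix such a $\Phi$, and choose $\eps$ so that $\Phi$ is $\eps$-invariant. Let $y_0\in\cB^\vee(W)$ be the torsion line bundle whose sections over $\C$ satisfy $F(z+\lambda)=\chi(\lambda)^{-1}F(z)$ for $\lambda\in\cO_L$. Then $x=(x_0,y_0)$ is fixed by $\eps$. Let $X$ be its infinitesimal neighbourhood of order $2(k+j-1)$.

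If $M$ is prime to $pq$, then $X_M=f_0^{-1}X$ is contained in $(\cB\smallsetminus0)\times Y_M$. It is the disjoint union of the neighbourhoods $X_\alpha$ of the points $(\alpha/M,y_0)$, for $\alpha\in(x_0+\cO_L)/M\cO_L$. For an $\eps$-invariant $W$-valued function $g$ on this finite set, put
\[
 \Pi_M(g)=f_{0*}\bigl(g\cdot\per_{X_M}\eta_M\bigr)\ \in\ H^0(X,\cP)_\eps .
\]

\subsection{Analytic realization}

\begin{prop}\label{prop:analytic}
There is a $W$-linear map $\ev\colon H^0(X,\cP)_\eps\to\C$ such that, for all $M$ and $g$ as above,
\[
 \ev\Pi_M(g)=\sum_{\alpha\in(x_0+\cO_L)/\eps^\Z}g(\alpha)\Phi(\alpha)\frac{\overline{N\alpha}^{\,j}}{(N\alpha)^k}\,|N\alpha|^{-2s}\Big|_{s=0}.
\]
\end{prop}

\begin{proof}
\emph{The functional.} Uniformize the first factor of the source of $f_0$ as $V/M\cO_L$, so that $[M]$ is the projection onto $V/\cO_L$. Put $\mathbf e(w,z)=\exp\sum_i(w_i\bar z_i-\bar w_iz_i)$. For small $w\in\C^2$, the unitary characters $\chi\cdot\mathbf e(w,\cdot)$ parametrize a neighbourhood $Y$ of $y_0$. Smooth sections of $\cP_M$ over $\cB\times Y$ are the functions with
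\[
 F(z+\lambda,w)=\chi(\lambda)^{-1}\mathbf e(w,\lambda)^{-1}F(z,w)\qquad(\lambda\in M\cO_L).
\]
The rigidification along $D$ is $F(0,w)=1$. The holomorphic structure on each slice $\cB\times y$ is given by $\bar\partial_z$, and $\eps^*F(z,w)=F(\eps z,\bar\eps^{-1}w)$. For $\alpha\in x_0+\cO_L$ put
\[
 \ev_\alpha F=\Phi(\alpha)\,(\partial_{w_1}\partial_{w_2})^j\Bigl[\mathbf e(w,\alpha)\,\bigl((\partial_{z_1}\partial_{z_2})^{k-1}F\bigr)(\alpha,w)\Bigr]_{w=0}.
\]
This depends only on $\alpha$ modulo $M\cO_L$. Since $N\eps=1$, we have $\ev_\alpha\eps^*F=\ev_{\eps\alpha}F$. For $M=1$ we get one invariant functional $\ev$ on $H^0(X_\C,\cP)$, and for general $M$ its pullback to $X_\alpha$ is $\ev_\alpha$. We shall prove the formula up to a non-zero constant independent of $M$ and $g$, which can be absorbed into $\ev$.

\emph{A transgression.} On $V\times\mathbb R_{>0}^2$ put $\mathsf d=\bar\partial_z+d_u$. The form
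\[
 \Theta_0(z,u)=e^{-u_1|z_1|^2-u_2|z_2|^2}\,\mathsf d(u_1\bar z_1)\wedge\mathsf d(u_2\bar z_2)
\]
is $\mathsf d$-closed, and so is
\[
 \Theta=\sum_{\lambda\in M\cO_L}\chi(\lambda)\,\mathbf e(w,\lambda)\,\Theta_0(z+\lambda,u).
\]
Applying $\eps^*$ to $\Theta$ amounts to replacing $u_i$ by $|\eps_i|^2u_i$. Let $S$ be the sector between the ray $u_1=u_2$ and its image under this substitution. On $S$, the form $\Theta$ and its derivatives decay rapidly as $u\to\infty$, provided $z\notin M\cO_L$. They also decay rapidly as $u\to0$, by Poisson summation, because $\chi$ is non-trivial on $M\cO_L$.

Let $\beta$ be the integral of $\Theta$ along the ray $u_1=u_2$, and let $H$ be its integral over $S$. By Stokes' theorem,
\[
 \bar\partial_z\beta=0,\qquad\eps^*\beta-\beta=\pm\bar\partial_zH .
\]
The term $\lambda=0$ of $\beta$ is the Bochner--Martinelli form
\[
 \beta_0=\frac{\bar z_1d\bar z_2-\bar z_2d\bar z_1}{|z|^4},\qquad |z|^2=|z_1|^2+|z_2|^2,
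\]
and $\beta-\beta_0$ is smooth near $z=0$.

\emph{The torsor.} Let $T$ be the torsor of $\eta_M$. Near $0\times Y$ it is given by the \v Cech cocycle $F_0/(z_1z_2)$ on the cover by $\{z_1\ne0\}$ and $\{z_2\neq0\}$, where $F_0$ is a holomorphic frame extending the rigidification. We have dropped a non-zero constant which depends only on $\omega$. Write $F_0=1+z_1F_1+z_2F_2$, with $F_i$ smooth and holomorphic in $z$. The last two terms contribute a coboundary. So $T$ has smooth local sections $s_i$ on $\{z_i\neq0\}$, holomorphic in $z$, with $s_2-s_1=1/(z_1z_2)$. The section
\[
 s'=s_1+\frac{\bar z_2}{z_1|z|^2}=s_2-\frac{\bar z_1}{z_2|z|^2}
\]
satisfies $\bar\partial_zs'=\beta_0$. Extend $s'$ from a neighbourhood of $0\times Y$ to $(\cB\smallsetminus0)\times Y$ by a partition of unity.

Now $\beta-\bar\partial_zs'$ is smooth and $\bar\partial_z$-closed on $\cB\times Y$. Since the flat bundles on the slices are non-trivial, expansion in Fourier series shows that it is $\bar\partial_z$ of a smooth section. Hence $T$ has a smooth section $s$ with $\bar\partial_zs=\beta$. The difference $\eps^*s-s\mp H$ is holomorphic on each punctured slice. It extends to the slice by Hartogs' theorem, and therefore vanishes.

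\emph{The period.} A holomorphic section of $T$ near $X_M$ differs from $s$ by a smooth section of $\cP_M$. The functional $\sum_\alpha g(\alpha)\ev_\alpha$ is $\eps$-invariant on smooth sections. So $\ev\Pi_M(g)$ equals, up to our constant,
\[
 \sum_{\alpha\bmod M}g(\alpha)\ev_\alpha H
 =\int_S\sum_{\alpha\in x_0+\cO_L}g(\alpha)\Phi(\alpha)\,\overline{N\alpha}^{\,k+j}(u_1u_2)^{k-1}e^{-u_1|\alpha_1|^2-u_2|\alpha_2|^2}\,du_1du_2 .
\]
Insert a factor $(u_1u_2)^s$, where $s$ is now a complex variable. By the decay noted above, the integral is entire in $s$. For $\operatorname{Re}s\gg0$ it unfolds over the translates of $S$ to $\Gamma(k+s)^2$ times the series in the statement.
\end{proof}

\section{The reciprocity law}

We now combine the classes of Section~2 with the action of Section~1. A matrix $\gamma=\smat abcd$ acts on slopes by
\[
 \gamma r=\frac{c+dr}{a+br}.
\]
If $r$ is the slope $c'/a'$ of a column vector $(a',c')$, this is the linear action on that vector. When $pq\mid n$, the group $\Gamma(n)$ preserves $n\cO_{(pq)}$.

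\subsection{Elementary functions}

For an elementary function $\Phi$ put
\[
 Z_\Phi(r)=\sum_{\alpha\in(x_0+\cO_L)/\eps^\Z}\Phi(\alpha)\Psi(rN\alpha)\frac{\overline{N\alpha}^{\,j}}{(N\alpha)^k}\,|N\alpha|^{-2s}\Big|_{s=0}.
\]
Let $\Lambda_\Phi\subset\C$ be the image of $\ev$. It is a finitely generated $W$-module.

\begin{prop}\label{prop:recip}
For every $m\geq1$ there is a positive multiple $n$ of $pq$ with the following properties. The function $Z_\Phi$ maps $n\cO_{(pq)}$ to $\Lambda_\Phi$. For $\gamma\in\Gamma(n)$, the class of $Z_\Phi(\gamma r)-Z_\Phi(r)$ modulo $p^m\Lambda_\Phi$ is independent of $r\in n\cO_{(pq)}$.
\end{prop}

\begin{proof}
We work over $R_m$. Choose a positive integer $n_1\in\fa_m$ such that $Jn_1$ kills $\pr_1(X)$. Let $I\subset\cO_X$ be the ideal of $x$, and let $p^i$ kill the group $1+I$. Take $n$ divisible by $pq$ and $p^in_1$ and satisfying Proposition~\ref{prop:action}.

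\emph{The class of a slope.} Given $r\in n\cO_{(pq)}$, choose $M$ prime to $pq$ with $Mr\in n\cO$. Consider the \'etale isogeny
\[
 f_r\colon\cA\to\cA,\qquad(z,y)\longmapsto(Mz,\ y+JMrz).
\]
It commutes with $\eps$, and
\begin{equation}\label{eq:fr}
 f_r^*\cP\cong\cP_M\otimes\pr_1^*\cM_{M^2r}\cong\cP_M .
\end{equation}
The closed subset $D_r=f_r(\cB\times0)$ does not depend on $M$, and $\gamma D_r=D_{\gamma r}$.

The set $\cB\times Y_M$ is stable under $\ker f_r$. Its image $U_r$ is the complement of finitely many translates of $D_r$. Let $U\subset U_r$ be any open set of this form. Then $f_r^{-1}U=\cB\times Y$ with $Y\subset Y_M$. Also $\cP$ is a direct summand of $f_{r*}\cP_M$, because $\deg f_r$ is prime to $p$. So \eqref{eq:acyclic} gives
\begin{equation}\label{eq:acyclic2}
 H^\bullet(U,\cP)=0 .
\end{equation}
Define
\[
 \eta(r)=f_{r*}\eta_M\in H^1(U_r\smallsetminus D,\cP).
\]
The map $f_r$ is the identity on $D$, has the same first component as $f_0$, and \eqref{eq:fr} respects the rigidifications along $D$. Hence the residue of $\eta(r)$ is $\delta$.

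\emph{Its period.} On $\pr_1(X_\alpha)$ the homomorphism $JMr$ is constant. Its value $w_\alpha$ satisfies $Mw_\alpha=JMr\,x_0=0$. Let $T_\alpha$ be translation by $(0,w_\alpha)$. Then $f_r^{-1}X$ is the disjoint union of the schemes $T_\alpha^{-1}X_\alpha$, and $f_r=f_0\circ T_\alpha$ on each of them. In particular $X\subset U_r\smallsetminus D$.

The trivialization $\cP(Mz,w_\alpha)\cong\cP(z,0)$ gives an isomorphism $T_\alpha^*\cP_M\cong\cP_M$. It preserves $\delta_M$, so $T_\alpha$ lifts uniquely to the torsor of $\eta_M$. By this uniqueness, the $T_\alpha$ together identify the restrictions of the torsor to $f_r^{-1}X$ and to $X_M$, compatibly with $\eps$.

On $T_\alpha^{-1}X_\alpha$ we now have two isomorphisms $f_r^*\cP\cong\cP_M$. One is \eqref{eq:fr}, which uses the global trivialization of $\cM_{M^2r}$. The other comes from $f_r=f_0\circ T_\alpha$ and uses the rigidification. Their ratio is $Q_{M^2r}$. By the choice of $n$, this function on $X_\alpha$ is the $p^i$-th power of $Q_{M^2r/p^i}$, so it is constant. By Lemma~\ref{lem:Psi}(1) its value is
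\[
 g_r(\alpha):=Q_{M^2r}(\alpha/M)=\Psi(rN\alpha).
\]
In particular $g_r$ is a function of $\alpha$ modulo $M\cO_L$. We conclude, using Proposition~\ref{prop:analytic} for the second equality, that
\begin{equation}\label{eq:period}
 \per_X\eta(r)=\Pi_M(g_r)\bmod p^m,\qquad\ev\Pi_M(g_r)=Z_\Phi(r).
\end{equation}

\emph{The cocycle.} Let $\gamma\in\Gamma(n)$. It acts trivially on $H^2(\cA,\cP)$. So by \eqref{eq:mumford} there is a unique class
\[
 \zeta_\gamma\in H^1(\cA\smallsetminus(D\cup\gamma D),\cP)
\]
with residue $\delta-\gamma_*\delta$, and this class is $\eps$-invariant. Put $U=U_{\gamma r}\cap\gamma U_r$. On $U\smallsetminus(D\cup\gamma D)$, the classes $\eta(\gamma r)$ and $\gamma_*\eta(r)+\zeta_\gamma$ both have residue $\delta$. They are equal by \eqref{eq:acyclic2}.

This open set contains $X$. Since $\gamma$ commutes with $\eps$ and acts trivially on $X$ and $\cP|_X$, we get
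\[
 \per_X\eta(\gamma r)-\per_X\eta(r)=\per_X\zeta_\gamma .
\]
The right-hand side does not involve $r$. Now apply \eqref{eq:period}.
\end{proof}

\subsection{Additive twists of Hecke \texorpdfstring{$L$}{L}-values}

Assume from now on that $p\nmid\ell\,\Nm\ff$. Since $\psi\neq\psi^\sigma$, infinitely many primes $\fq$ of $K$ split in $L$ as $\fQ\fQ^\sigma$ with $\psi(\fQ)\neq\psi(\fQ^\sigma)$. Fix one which is prime to $p\ell\,\Nm\ff$, and let $q$ be its residue characteristic.

Let $\fb$ run through integral representatives of the class group of $K$, chosen prime to $\fl$. Put
\[
 Z_\fb(r)=\frac1{|\cO^\times|\,\Omega}\sum_{0\neq\beta\in\fb^{-1}}\frac{A(\beta\fb)\Psi(r\beta)}{\Nm(\beta\fb)^s}\Big|_{s=0}.
\]

\begin{thm}[Reciprocity law]\label{thm:recip}
There is a positive multiple $n_0$ of $pq$, with $n_0\fb^{-1}\subset\fa_1$ for all $\fb$, such that the following holds.
\begin{enumerate}
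\item On $\cD=n_0\cO_{(pq)}$ the functions $Z_\fb$ are periodic modulo $n_0\cO$ and take values in a finitely generated $W$-module.
\item For every $m$ there is a multiple $n$ of $n_0$ such that, for $\gamma\in\Gamma(n)$, the class of
\[
 Z_\fb(\gamma r)-Z_\fb(r)\quad\text{modulo }p^m\overline\Z_p
\]
is independent of $r\in n\cO_{(pq)}$.
\end{enumerate}
\end{thm}

\begin{proof}
It suffices to write $Z_\fb(r)$ as a finite $\C$-linear combination of functions $Z_\Phi(\rho r)$, with $\Phi$ elementary and $\rho\in K^\times$. Indeed, Proposition~\ref{prop:recip} holds for all $m$, and scaling $r$ by $\rho$ only conjugates the group by $\mathrm{diag}(1,\rho)$. Periodicity is clear, since $\Psi$ is trivial on $\fa_1$.

We have
\[
 \bigl(\psi(\fQ)-\psi(\fQ^\sigma)\bigr)A(\fn)=\sum_{\substack{N\fA=\fn\fq\\(\fA,\ff\fl)=1}}\psi(\fA)\bigl(1_{\fQ\mid\fA}-1_{\fQ^\sigma\mid\fA}\bigr).
\]
Insert this into $Z_\fb$ and split the sum according to the class of $\fA$. In a class which occurs, choose $\fA_0$ prime to $pq\ell\ff$ and write $N\fA_0=\rho_0\fb\fq$. Then $\fA=\alpha\fA_0$ and $\beta=u\rho_0N\alpha$ with $u\in\cO^\times$. The contribution of $(\fA_0,u)$ is a constant multiple of
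\[
 \sum_{\alpha\in L^\times/\eps^\Z}\Phi_0(\alpha)\Psi(u\rho_0rN\alpha)\frac{\overline{N\alpha}^{\,j}}{(N\alpha)^k}|N\alpha|^{-2s}\Big|_{s=0},
\]
where $\Phi_0$ is a product of locally constant, compactly supported local functions. At $p$ the local factor is the characteristic function of the integers. At $\fl$ it is supported on the units. At $\fq$ it is $1_\fQ-1_{\fQ^\sigma}$, which is supported on the integers and has integral zero.

Replace $\Phi_0(\alpha)$ by $\Phi_0(\varpi_0\alpha)$, where $\varpi_0$ generates $\fl^h$. This rescales $r$ and the sum, and the support is now disjoint from $\cO_L$. Expand the function in characters on each of the finitely many cosets of $\cO_L$ which meet its support. Each character that occurs has order prime to $p$ and is non-trivial at $\fq$. So the function is a linear combination of elementary functions. These are invariant under $\eps$ once $\eps$ is replaced by a suitable power.
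\end{proof}

\section{Application to special values of Hecke \texorpdfstring{$L$}{L}-functions}

We relate the functions $Z_\fb$ to the numbers $\cL(\xi)$, and then use the reciprocity law to move a value of minimal valuation into the $\fl$-adic tower. The hypotheses of Theorem~\ref{thm:B} are in force until the proof of Theorem~\ref{thm:A}.

\subsection{Additive and multiplicative twists}

For fixed $\fb$, the \emph{level} of $r\in\cD$ is the largest integral ideal $\fc$ with $\Psi(r\fc\fb^{-1})=1$. All $\Psi_\fr$ are non-trivial, so by approximation every ideal prime to $pq$ is a level. For $r$ of level $\fc$ and a ray class character $\xi$ modulo $\fc$, put
\[
 S_\fb(r,\xi)=\sum_{u\in(\cO/\fc)^\times}\xi((u))^{-1}Z_\fb(ur).
\]

\begin{lem}\label{lem:gauss}
If $\xi$ has conductor $\fc$, there is a $p$-adic unit $G$ with
\[
 S_\fb(r,\xi)=\frac Gh\sum_\theta\theta(\fb)^{-1}\cL(\xi\theta),
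\]
where $\theta$ runs over the characters of the class group of $K$. If $\fc=\fl^t$ with $t\geq2$ and $\xi$ is imprimitive, then $S_\fb(r,\xi)=0$.
\end{lem}

\begin{proof}
In the first case $\sum_u\xi((u))^{-1}\Psi(ur\beta)=G\,\xi(\beta\fb)$ for all $\beta\in\fb^{-1}$. Here $G$ is a Gauss sum times a root of unity, so it is an algebraic integer with $G\bar G=\Nm\fc$. Summing over $\beta$ gives $G$ times the part of $\cL(\xi)$ coming from the class of $\fb$. In the second case the sum over $u$ vanishes whenever $\beta\fb$ is prime to $\fl$, and $A(\beta\fb)=0$ otherwise.
\end{proof}

We need one non-zero value. Rohrlich's theorem \cite{Roh} states that, for a cuspidal representation of $\mathrm{GL}_2$ over a number field and a finite set of primes, there are infinitely many ray class characters unramified at those primes for which the twisted central value is non-zero.

\begin{lem}\label{lem:nonzero}
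There is a character $\xi$ of conductor prime to $pq$ with $\cL(\xi)\neq0$.
\end{lem}

\begin{proof}
In the unitary normalization, the point $s=0$ becomes $(k-j)/2$. If $k-j\neq1$, it lies outside the open critical strip. The primitive value is then non-zero, by non-vanishing on $\operatorname{Re}s\geq1$, the functional equation and criticality. So any $\xi$ of large $\fl$-power conductor works.

If $k-j=1$, apply Rohrlich's theorem to the automorphic induction of $\psi$ to $K$, which is cuspidal since $\psi\neq\psi^\sigma$. Removing finitely many Euler factors does not create a zero at the centre.
\end{proof}

By Theorem~\ref{thm:recip}(1), the valuations of the non-zero numbers $Z_\fb(r)$ are discrete and bounded below. Put
\[
 \mu_0=\min_{\fb,\ r\in\cD}v(Z_\fb(r)).
\]
Dividing the formula of Lemma~\ref{lem:gauss} by $G$ and summing over $\fb$ gives
\begin{equation}\label{eq:lower}
 v(\cL(\xi))\geq\mu_0\qquad\text{for all $\xi$ of conductor prime to $pq$}.
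\end{equation}
By Lemma~\ref{lem:nonzero}, $\mu_0$ is finite.

\subsection{Modular symbols with prime power denominators}\label{ss:symbols}

Fix $\fb$ for which the minimum $\mu_0$ is attained. Divide $Z_\fb$ by a number of valuation $\mu_0$ and reduce. This gives a non-zero function $Z\colon\cD\to\overline{\mathbb F}_p$.

Take $n$ as in Theorem~\ref{thm:recip}(2), with $v(p^m)>\mu_0$. Choose $\nu\in\cO$ prime to $\fl$, and a generator $\varpi$ of a positive power of $\fl$, such that $n\mid\varpi\nu$ and $\varpi\equiv1\bmod\nu$. Put
\[
 \Gamma=\Gamma(\varpi\nu),\qquad\cD'=\nu\cO_{(pq)}.
\]
Since $\cD=n_0\cO+\cD'$, the function $Z$ is non-zero on $\cD'$. By the reciprocity law,
\[
 \varphi(\gamma)=Z(\gamma r)-Z(r)\qquad(\gamma\in\Gamma,\ r\in\cD')
\]
is independent of $r$. It is therefore a homomorphism $\Gamma\to\overline{\mathbb F}_p$.

We shall use a standard description of $\Gamma$-orbits. Two non-zero vectors in $K^2$ are $\Gamma$-equivalent if their entries generate the same fractional ideal $\mathfrak g$ and they are congruent modulo $\varpi\nu\mathfrak g$. This is immediate locally, and it follows globally from strong approximation for the stabilizer $\mathbb G_a$.

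\begin{prop}\label{prop:denominator}
There are $i\geq1$ and $c\in\nu\cO$ prime to $\fl$ such that $Z(c/\varpi^i)\neq0$. The same then holds, with the same $c$, for all $i$ in an infinite arithmetic progression.
\end{prop}

\begin{proof}
Let $\mathcal R\subset\cD'$ be the set of fractions $c/a$ with $c\in\nu\cO$, $a\in\varpi\cO$ and $a\cO+c\cO=\cO$. It is $\Gamma$-stable. The matrices $\smat1b01\in\Gamma$ fix $r=0$, so $\varphi$ vanishes on them. Hence, for such a fraction,
\begin{equation}\label{eq:moda}
 Z(c/a)\text{ depends only on $c$ and on $a$ modulo }c\nu .
\end{equation}
So the second assertion follows from the first. Suppose that the first fails:
\begin{equation}\label{eq:hyp}
 Z(c/\varpi^i)=0\qquad\text{for all $i\geq1$ and all $c\in\nu\cO$ prime to $\fl$}.
\end{equation}

\emph{Step 1: a relation.} Let $c\in\nu\cO$ be prime to $\fl$. Let $a_1,a_2\in\cO$ be prime to $c\fl$, and let $i_1,i_2\geq2$. Suppose that
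\begin{equation}\label{eq:cond}
 a_1\mid\varpi^{i_1}-1,\quad a_2\mid\varpi^{i_2}-1,\quad a_1\equiv a_2\bmod\varpi^2,\quad a_2\varpi^{i_1}\equiv a_1\varpi^{i_2}\bmod c\nu .
\end{equation}
We claim that $Z(c/\varpi a_1)=Z(c/\varpi a_2)$.

Put $s_1=(\varpi^{i_1}-1)/a_1$ and $s_2=(\varpi^{i_2}-1)/a_2$. Both lie in $\nu\cO$ and are prime to $\fl$, and $\tau=s_2-s_1$ lies in $\varpi^2\nu\cO$. Moreover
\[
 \Delta:=a_2\varpi^{i_1}-a_1\varpi^{i_2}=a_2-a_1-\tau a_1a_2 .
\]
It follows that the matrix
\[
 \gamma=\begin{pmatrix}1+\tau a_2&\varpi\Delta/c\\ \tau c/\varpi&1-\tau a_1\end{pmatrix}
\]
has determinant $1$, lies in $\Gamma$, and satisfies
\[
 \gamma\begin{pmatrix}\varpi a_1\\c\end{pmatrix}=\begin{pmatrix}\varpi a_2\\c\end{pmatrix},
 \qquad
 \gamma\begin{pmatrix}\varpi^{i_1+1}\\cs_1\end{pmatrix}=\begin{pmatrix}\varpi^{i_2+1}\\cs_2\end{pmatrix}.
\]
The second equation and \eqref{eq:hyp} give $\varphi(\gamma)=0$. The first then gives the claim.

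\emph{Step 2: invariance under a dilation.} The norms of the units of $\widehat\cO$ congruent to $1$ modulo $\nu^2$ form an open subgroup of $\widehat\Z^\times$. Choose an even integer $e>0$ such that this subgroup contains all units congruent to $1$ modulo $e$. We claim that
\begin{equation}\label{eq:dilation}
 Z(r/\varpi^e)=Z(r)\qquad(r\in\mathcal R).
\end{equation}
Write $r=c/a$. By periodicity, neither side changes if $c$ is changed modulo $\nu a\varpi^{e+1}$. By Dirichlet's theorem we may thus assume that $c=\nu\pi$, where $\pi$ is a prime element of degree one and $\Nm\pi>|(\cO/\nu^2)^\times|$. Let $d$ be the order of $\varpi$ modulo $c\nu=\pi\nu^2$. It is prime to $\Nm\pi$.

Choose a prime element $a_2$, prime to $c\fl$, with
\[
 \varpi a_2\equiv\varpi^ea\bmod c\nu,\qquad\gcd(\Nm a_2-1,\,d)\mid e .
\]
This is possible for the following reason. At a prime number $p'\mid d$, the first condition restricts $a_2$ only modulo $\nu^2$. So $\Nm a_2$ can be placed anywhere in a coset of $\Z_{p'}^\times\cap(1+e\Z_{p'})$. Since $e$ is even, every such coset contains an element $x$ with $\ord_{p'}(x-1)\leq\ord_{p'}(e)$. These are open conditions at finitely many primes, and Dirichlet's theorem applies.

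Next choose $a_1\in\cO$ with $a_1\equiv a_2\bmod\varpi^2$ and $\varpi a_1\equiv a\bmod c\nu$. Let $i_1\geq2$ be divisible by $d$ and by the order of $\varpi$ modulo $a_1$. Let $i_2\geq2$ be divisible by $\Nm a_2-1$ and congruent to $e$ modulo $d$. Then \eqref{eq:cond} holds. By \eqref{eq:moda} and Step~1,
\[
 Z(c/a)=Z(c/\varpi a_1)=Z(c/\varpi a_2)=Z(c/\varpi^ea).
\]

\emph{Step 3: $\varphi=0$.} Only elements $\beta$ prime to $\fl$ contribute to $Z_\fb$, and $\Psi_\fl\neq1$. So for some $i_0\geq1$ we have
\begin{equation}\label{eq:depleted}
 \sum_{b\in\varpi^{-i_0}\nu\cO/\varpi\nu\cO}Z(r+b)=0\qquad(r\in\cD').
\end{equation}
Let $r\in\mathcal R$, and let $i>i_0$ be a multiple of $e$. For $b\in\varpi^{-i_0}\nu\cO$, the fraction $r+\varpi^ib$ lies in $\mathcal R$. By \eqref{eq:dilation} and periodicity,
\[
 Z(r/\varpi^i+b)=Z(r+\varpi^ib)=Z(r).
\]
Now apply \eqref{eq:depleted} at $r/\varpi^i$. The number of terms is a power of $\ell$, so $Z(r)=0$. Thus $Z$ vanishes on the $\Gamma$-stable set $\mathcal R$, and $\varphi=0$.

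\emph{Step 4: $Z=0$ on $\cD'$.} Fix $r\in\cD'$. The order of $\psi/\psi^\sigma$ is not a power of $p$. So there is an ideal $\fA$, prime to $p\varpi\nu\Nm\ff$, such that the root of unity $\zeta=\psi(\fA/\fA^\sigma)$ does not reduce to $1$. Choose a prime $\fR$ of $L$, of degree one and large norm, of the form
\[
 \fR=\alpha\,\fA/\fA^\sigma,\qquad\alpha\equiv1\bmod p\varpi\nu\Nm\ff .
\]
Then $N\fR$ is generated by the prime element $\pi=N\alpha$, which is congruent to $1$ modulo $p\varpi\nu$. The reductions of $\psi(\fR)$ and $\psi(\fR^\sigma)$ are those of $\zeta$ and $\zeta^{-1}$.

The part of $Z_\fb(r)$ with $\pi\nmid\beta\fb$ can be computed in two ways: by removing the Euler factor at $\pi$, or by orthogonality of additive characters, using Lemma~\ref{lem:Psi}(2). This gives
\[
 Z(r)-\bigl(\psi(\fR)+\psi(\fR^\sigma)\bigr)Z(\pi r)+\psi(\fR)\psi(\fR^\sigma)Z(\pi^2r)
 =Z(r)-\frac1{\Nm\pi}\sum_{b\in\varpi\nu\cO/\pi\varpi\nu\cO}Z(r+b/\pi).
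\]
We may assume that $r$ is integral at $\pi$. The vectors $(1,\pi r)$, $(1,\pi^2r)$, and $(\pi,\pi r+b)$ for $\pi\nmid b$, are then $\Gamma$-equivalent to $(1,r)$. By Step~3, all values of $Z$ in the identity equal $Z(r)$. We obtain $(1-\zeta)(1-\zeta^{-1})Z(r)=0$, so $Z(r)=0$. This contradicts the fact that $Z$ is non-zero on $\cD'$.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The group $\Gamma$ is finitely generated and has finitely many orbits on $\mathcal R$. Hence $Z(\mathcal R)$ is contained in a finite field $\mathbb F$.

Let $r=c/\varpi^i$ be as in Proposition~\ref{prop:denominator}, with $i$ large. Its level is $\fl^t$, where $t-i\ord_\fl(\varpi)$ is constant. So $t$ runs through an infinite arithmetic progression. The function $u\mapsto Z(ur)$ on $(\cO/\fl^t)^\times/\cO^\times$ is non-zero and takes values in $\mathbb F$. The order of this group is prime to $p$, so it has a character $\xi_0$ with
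\[
 \sum_{u\in(\cO/\fl^t)^\times}\xi_0(u)^{-1}Z(ur)\neq0\quad\text{in }\overline{\mathbb F}_p .
\]
Raising to the power $|\mathbb F|$ shows that all the characters $\xi_0^{|\mathbb F|^a}$, $a\geq0$, have the same property.

Each of these characters extends to a ray class character $\xi$ modulo $\fl^t$, and $v(S_\fb(r,\xi))=\mu_0$. By Lemma~\ref{lem:gauss}, $\xi$ is primitive. Since $p\nmid h$, the same lemma gives a class group character $\theta$ with $v(\cL(\xi\theta))\leq\mu_0$. Equality holds by \eqref{eq:lower}.

As $\xi_0$ is non-trivial on $1+\fl^{t-1}$, its order is divisible by $\ell^{\,t/e_\fl-O(1)}$. The multiplicative order of $|\mathbb F|$ modulo this power of $\ell$ is $\gg\ell^{t/e_\fl}$. We have therefore found $\gg\ell^{t/e_\fl}$ characters of conductor $\fl^t$ whose $L$-value has valuation $\mu_0$.

In particular, $\mu_0$ is the minimum of $v(\cL(\xi))$ over the characters of $\fl$-power conductor, so it does not depend on $q$. We may choose $q$ prime to the conductor of any given $\xi$. Hence \eqref{eq:lower} holds for all $\xi$ of conductor prime to $p$, and $\mu=\mu_0$.
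\end{proof}

For Theorem~\ref{thm:A} we use the integrality theorem of Kings and Sprang \cite[Theorem~4.10]{KS}. Let $\psi'$ be a Hecke character of $L$ with the infinity type of $\psi$ and with conductor dividing $\ff'\neq\cO_L$. Let $\mathfrak C$ be an integral ideal prime to $\ff'$. Then
\[
 \bigl(\psi'(\mathfrak C)\Nm\mathfrak C-1\bigr)\frac{L_{\ff'}(\psi',0)}{\Omega}
\]
is algebraic, and it is integral outside $\Nm(\ff'\mathfrak C)\,d_L$, where $d_L$ is the discriminant of $L$. The period $\Omega$ depends only on the infinity type and on a fixed CM abelian scheme with chosen differentials. Changing $\Omega$ by a factor in $\overline\Q^\times$ does not affect Theorem~\ref{thm:A}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix, independently of $p$, a split prime $\fQ$ prime to $\ell\,\Nm\ff$ with $\psi(\fQ)\ne\psi(\fQ^\sigma)$. Fix also a character $\xi_1$ with $\cL(\xi_1)\neq0$, as in Lemma~\ref{lem:nonzero}.

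Let $\xi$ have $\fl$-power conductor. Apply the integrality theorem to $\psi\cdot\xi\circ N$, with $\mathfrak C=\fQ$ and with $\mathfrak C=\fQ^\sigma$, and subtract. This shows that $(\psi(\fQ)-\psi(\fQ^\sigma))\cL(\xi)$ is integral outside a finite set of primes which does not depend on $\xi$.

Hence, for all but finitely many inert $p$ and for every isomorphism $\C\cong\overline\Q_p$, the hypotheses of Theorem~\ref{thm:B} hold, all these numbers $\cL(\xi)$ are integral, $\xi_1$ is unramified at $p$, and the algebraic number $\cL(\xi_1)$ is a unit. Since $\mu$ is attained in the $\fl$-adic tower, $\mu\geq0$. Since $\cL(\xi_1)$ is a unit, $\mu\leq0$. So $\mu=0$, and Theorem~\ref{thm:B} gives the first assertion.

If $\ell$ splits in $K$, there are $O(\ell^t)$ characters of conductor dividing $\fl^t$. The exponents in an arithmetic progression have bounded gaps, so the lower density is positive.
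\end{proof}

\end{document}
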